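# Conformal holonomy: the irreducible and the Lorentzian classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible conformal holonomy algebras in every dimension and signature. The list has eight entries, three of which come from holomorphic Einstein metrics. We also classify all conformal holonomy algebras of Lorentzian manifolds, irreducible or not. Both classifications hold for smooth structures, and every algebra listed is realised.

## 1. Introduction

Let $(M,[g])$ be a connected smooth conformal manifold of signature $(p,q)$ and dimension $n=p+q\ge3$. Its *conformal holonomy algebra* $\mathfrak h\subset\mathfrak{so}(V)$, where $V=\mathbb R^{p+1,q+1}$, is the holonomy algebra of the normal tractor connection. Leitner [L1] ends with two questions. Which geometries have irreducible conformal holonomy? What is the complete list of conformal holonomy groups? For connected holonomy groups, we answer the first in all signatures and the second in Lorentzian signature.

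### Previous results

* Armstrong [Ar] classified conformal holonomy in Riemannian signature. Invariant nondegenerate subspaces correspond to Einstein products [L1, Ar].
* Irreducible holonomy was classified in Lorentzian signature [DL, ADL], and under the assumption of transitivity on the Möbius sphere [Al].
* For real-analytic structures of odd dimension, $\mathfrak h$ is the holonomy of the Ricci-flat ambient metric, so Berger's list applies [ČGGH, ADL].
* If some metric in the class has zero Cotton tensor, $\mathfrak h$ is a Berger algebra [Le1]. The lack of a general Berger criterion is named as the obstacle to a classification in [ADL, Li].
* Lorentzian structures with an invariant null plane were characterised in [Le1]. For the related cones of index two, [ACL] describes the holonomy in part of the null-line case. These works do not classify the algebras preserving a null plane.

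### New results

For $\mathfrak h\subset\mathfrak{so}(V)$, let $\mathcal K_0(\mathfrak h)$ be the space of $R\in\Lambda^2V^*\otimes\mathfrak h$ that satisfy the first Bianchi identity and have zero Ricci contraction. Call $\mathfrak h$ a *Ricci-flat Berger algebra* if it is spanned by the values of such tensors.

**Theorem A.** *If $n\ne4$, every conformal holonomy algebra is a Ricci-flat Berger algebra.*

The proof is short. It combines Gover's $W$-tractor with the Ambrose–Singer theorem.

**Theorem B.** *For $n\ge3$, the irreducible conformal holonomy algebras are exactly the following, in their standard representations.*

| | $\mathfrak h$ | $(p,q)$ | geometry |
|---|---|---|---|
| 1 | $\mathfrak{so}(p+1,q+1)$ | any | generic |
| 2 | $\mathfrak{su}(r,s)$; $r,s\ge1$, $r+s\ge3$ | $(2r-1,2s-1)$ | Fefferman spaces |
| 3 | $\mathfrak{sp}(r,s)$; $r,s\ge1$ | $(4r-1,4s-1)$ | quaternionic Fefferman spaces |
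| 4 | $\mathfrak g_{2(2)}$ | $(2,3)$, $(3,2)$ | generic 2-plane fields |
| 5 | $\mathfrak{spin}(3,4)$ | $(3,3)$ | generic 3-plane fields |
| 6 | $\mathfrak{so}(m,\mathbb C)$; $m\ge5$ | $(m-1,m-1)$ | holomorphic Einstein |
| 7 | $\mathfrak g_2^{\mathbb C}$ | $(6,6)$ | holomorphic nearly Kähler |
| 8 | $\mathfrak{spin}(7,\mathbb C)$ | $(7,7)$ | holomorphic nearly parallel $G_2$ |

The geometries in rows 1–5 are known [ČG2, Al, N, Br, HS]. Those in rows 6–8 are described in Proposition 6.

It was surmised in [ADL] that the isotropy algebra of an irreducible symmetric space, other than $\mathfrak{so}(V)$, never occurs. Row 6 disproves this. Theorem B also excludes $\mathfrak{psu}(2,1)\subset\mathfrak{so}(4,4)$ and $\mathfrak{psp}(2,1)\subset\mathfrak{so}(6,8)$, whose smooth case was left open there.

The Lorentzian list needs some notation.

* The *special* algebras are $\mathfrak{su}(m)$ and $\mathfrak{sp}(m)$ for $m\ge2$, $\mathfrak g_2$ and $\mathfrak{spin}(7)$, in their Euclidean holonomy representations.
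* A *Ricci-flat block* is a special algebra, or $\mathfrak{su}(1,m)$ with $m\ge2$, or $\mathfrak{so}(V')$ with $\dim V'\ge4$.
* For a null plane $L\subset V=\mathbb R^{2,n}$, write $V=L\oplus E\oplus L^*$ with $E$ Euclidean. The stabiliser of $L$ is $(\mathfrak{gl}(L)\oplus\mathfrak{so}(E))\ltimes\mathfrak n$, where $\mathfrak n=(L\otimes E)\oplus\Lambda^2L$ is a Heisenberg algebra. For $0\ne I\in L$ put $\mathfrak a_I=\{\alpha\in\mathfrak{gl}(L):\alpha I=0\}$.
* A *scroll of rank $\rho\ge0$* in $L\otimes E_0$ is a subspace
$$\operatorname{span}\{\ell\otimes j_\nu(\ell^{d_\nu}):\ \ell\in L,\ 1\le\nu\le\rho\},$$
where $\bigoplus j_\nu:\bigoplus_{\nu=1}^\rho S^{d_\nu}L\to E_0$ is linear and injective, and $d_\nu\ge0$.

**Theorem C.** *A subalgebra $\mathfrak h\subset\mathfrak{so}(2,n)$, $n\ge3$, is the conformal holonomy algebra of a Lorentzian manifold if and only if it has one of the following forms, with $r\geq 0$.*

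**(I)** *$V=V_0\oplus\dots\oplus V_r$ orthogonally and $\mathfrak h=\mathfrak k_1\oplus\dots\oplus\mathfrak k_r$. Each $\mathfrak k_i\subset\mathfrak{so}(V_i)$ is a Ricci-flat block with $\dim V_i\ge5$.*

**(II)** *$V=\mathbb R^{1,1}\oplus V_0\oplus\dots\oplus V_r$ orthogonally, $0\neq I\in\mathbb R^{1,1}$ is null, and $\mathfrak h=\bigoplus_{i\ge1}\mathfrak k_i\ltimes(I\wedge V_i')$. Each $\mathfrak k_i\subset\mathfrak{so}(V_i)$ is a Ricci-flat block. Either $V_i'=V_i$, or $V_i'=0$ and $\dim V_i\ge5$.*

**(III)** *$\mathfrak h=(\mathfrak a\oplus\mathfrak k)\ltimes(U+[U,U])$, subject to the following conditions.*

* *$E=E_0\oplus\dots\oplus E_r$ orthogonally and $\mathfrak k=\mathfrak k_1\oplus\dots\oplus\mathfrak k_r$. Each $\mathfrak k_i\subset\mathfrak{so}(E_i)$ is a nonzero irreducible Riemannian holonomy algebra.*
* *$U=U_0\oplus\dots\oplus U_r$, where $U_i\subset L\otimes E_i$ is an $(\mathfrak a\oplus\mathfrak k)$-submodule. Call an index $i\ge1$ **full** if $U_i=L\otimes E_i$.*
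* *If $i\ge1$ is not full, then $\mathfrak k_i$ is a Ricci-flat block, and $\dim E_i\ge5$ if $U_i=0$.*
* *One row of the following table holds, where $E_0'$ is any subspace of $E_0$.*

| $\mathfrak a$ | $\mathfrak k_i$ for full $i$ | $U_0$ | further condition |
|---|---|---|---|
| $0$ | special, or $\mathfrak{so}(m)$ with $m\ge3$ | scroll of rank $\rho$ | $\rho\ne1$ if no index is full |
| $\mathfrak{sl}(L)$ | special, or $\mathfrak{so}(m)$ with $m\ge3$ | $L\otimes E_0'$ | $U\ne0$ |
| $\mathfrak a_I$ or $\mathfrak{gl}(L)$ | arbitrary | $L\otimes E_0'$ | some full $\mathfrak k_i$ is not special |

The three families overlap. For $n=3$ they give $0$, $\mathfrak{sl}(L)\ltimes\mathfrak n$ and $\mathfrak{so}(2,3)$. For four-dimensional spacetimes they give exactly eleven algebras:
$$0,\quad\mathfrak{so}(2,4),\quad\mathfrak{su}(1,2),\quad\mathfrak{so}(1,4),\quad\mathfrak{so}(2,3),\quad\mathfrak{so}(1,3)\ltimes\mathbb R^{1,3},\quad\mathfrak{heis}_5,$$
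$$\mathfrak{sl}_2\ltimes\mathfrak{heis}_3,\quad\mathfrak{sl}_2\ltimes\mathfrak{heis}_5,\quad(\mathfrak a_I\oplus\mathfrak{so}(2))\ltimes\mathfrak{heis}_5,\quad(\mathfrak{gl}_2\oplus\mathfrak{so}(2))\ltimes\mathfrak{heis}_5 .$$

We do not classify reducible holonomy when $p,q\ge2$.

## 2. Preliminaries

We may assume that $M$ is simply connected. We write $(u\wedge v)w=\langle u,w\rangle v-\langle v,w\rangle u$.

### 2.1 Tractors

A metric $g$ in the class splits the tractor bundle as $\mathcal T=\mathbb RX\oplus TM\oplus\mathbb RY$. Here $X,Y$ are null and orthogonal to $TM$, and $\langle X,Y\rangle=1$. The line $\mathbb RX$ is canonical. At a given point, every null $Y$ with $\langle X,Y\rangle=1$ arises from some metric. With $\mathsf P$ the Schouten tensor, the connection is [BEG]
$$\nabla_\xi X=\xi,\qquad\nabla_\xi\eta=\nabla^g_\xi\eta-\langle\mathsf P\xi,\eta\rangle X-\langle\xi,\eta\rangle Y,\qquad\nabla_\xi Y=\mathsf P\xi. \tag{1}$$
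Its curvature is
$$\kappa(\xi,\eta)=\mathsf W(\xi,\eta)+X\wedge\mathsf C(\xi,\eta). \tag{2}$$
Here $\mathsf W$ is the Weyl tensor and $\mathsf C(\xi,\eta)=(\nabla_\xi\mathsf P)\eta-(\nabla_\eta\mathsf P)\xi$ is the Cotton tensor. Both are trace-free and have zero cyclic sum. Note that $\kappa X=0$.

If $g$ is Ricci-flat, (1) shows that $Y$ is parallel and that $\mathfrak h$ is the affine holonomy algebra of $g$.

We identify each fibre of $\mathcal T$ with $V$ by parallel transport along arbitrary paths. By Ambrose–Singer and continuity, **$\mathfrak h$ is spanned by the values of $\kappa$ at the points of any dense subset of $M$.**

**Lemma 1.** *If $Z\ne0$ is a parallel subbundle of $\mathcal T$, then $X\notin Z^\perp$ on a dense open set.*

*Proof.* By (1), a parallel subbundle containing $X$ over an open set also contains $TM$ and $Y$. ∎

Given finitely many nonzero invariant subspaces, we call a point *generic* if $X$ is orthogonal to none of them.

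**Lemma 2.** *If $\mathbb RI$ is an invariant line and $\mathfrak hv\subset\mathbb RI$, then $\mathfrak hv=0$. In particular $\mathfrak hI=0$.*

*Proof.* We have $\langle\kappa v,X\rangle=0$, whereas $\langle I,X\rangle\neq0$ at generic points. ∎

The next lemma is essentially in [L1, Ar].

**Lemma 3.** *Let $V=\bigoplus V_i$ be an invariant orthogonal decomposition with at least two nonzero summands. Then $\mathfrak h=\bigoplus\mathfrak h_i$, where $\mathfrak h_i\subset\mathfrak{so}(V_i)$ is a Ricci-flat Berger algebra. If $\dim V_i\le4$, then $\mathfrak h_i=0$.*

*Proof.* Write $X=\sum X_i$. If $\langle X_i,X\rangle=0$ on an open set, differentiation gives $X_i\in\mathbb RX$. Then $X$ lies in $V_i$ or $V_i^\perp$ at each point of that set, contrary to Lemma 1. So all $X_i$ are non-null on a dense set.

At such a point $\kappa X_i=0$. Choose $Y\in\operatorname{span}(X,X_1)$. Then $\mathsf C=0$, so $\kappa=\mathsf W$, and extension by zero gives $R\in\mathcal K_0(\mathfrak h)$. Pair symmetry and the Bianchi identity give $R=\sum R_i$ with $R_i\in\mathcal K_0(\mathfrak h\cap\mathfrak{so}(V_i))$. Each $R_i$ is a Ricci-flat curvature tensor on $V_i\cap X_i^\perp$, and such tensors vanish in dimension at most three. ∎

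### 2.2 Cones

A *cone* is a pseudo-Riemannian manifold $\mathcal C$ with a vector field $T$ satisfying $\nabla T=\mathrm{Id}$. Its curvature $\hat R$ annihilates $T$. Products of cones are cones. Where $T$ is non-null, the metric is locally $\pm dr^2+r^2g_N$.

Let $\mathcal C$ be Ricci-flat. Let $M\subset\mathcal C$ be a nondegenerate submanifold of codimension two along which $T$ is null and nonzero. Then $T\mathcal C|_M$, with $X=T$ and the Levi-Civita connection, is the normal tractor bundle of $M$ [ČG1].

Suppose in addition that $\mathcal C=\Sigma\times M$, where $\Sigma$ is a disc and $\hat R(T\Sigma,\cdot)=0$. Then the connection of $\mathcal C$ is pulled back from $M$, so
$$\mathfrak h=\mathfrak{hol}(\mathcal C). \tag{3}$$
In particular [L1, Ar], if the cones $\mathcal C_\pm=(\mathbb R_+\times N_\pm,\ \pm dr^2+r^2g_\pm)$ are Ricci-flat, then
$$\mathfrak h(N_-\times N_+)=\mathfrak{hol}(\mathcal C_-)\oplus\mathfrak{hol}(\mathcal C_+). \tag{4}$$
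One of the $N_\pm$ may be a point.

### 2.3 Weak curvature tensors

Let $E$ be Euclidean and $\mathfrak k\subset\mathfrak{so}(E)$. Let $\mathcal P(\mathfrak k)$ be the space of linear maps $Q:E\to\mathfrak k$ for which the cyclic sum of $\langle Q(x)y,z\rangle$ vanishes. Put $\operatorname{tr}Q=\sum_jQ(e_j)e_j\in E$, where $(e_j)$ is an orthonormal basis. We use two published results.

**(F1)** (Leistner [Le2].) If $\mathfrak k$ is spanned by the values of $\mathcal P(\mathfrak k)$, then $E=E_0\oplus\dots\oplus E_r$ and $\mathfrak k=\mathfrak k_1\oplus\dots\oplus\mathfrak k_r$, where each $\mathfrak k_i\subset\mathfrak{so}(E_i)$ is an irreducible Riemannian holonomy algebra. Moreover $\mathcal P(\mathfrak k)=\bigoplus\mathcal P(\mathfrak k_i)$.

**(F2)** (Galaev [G1].) A nonzero irreducible Riemannian holonomy algebra $\mathfrak k$ is spanned by the values of the trace-free elements of $\mathcal P(\mathfrak k)$ if and only if it is special or is $\mathfrak{so}(m)$ with $m\ge3$. All elements of $\mathcal P(\mathfrak k)$ are trace-free if and only if $\mathfrak k$ is special.

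If $R\in\mathcal K_0(\mathfrak k)$, then $R(e,\cdot)$ is a trace-free element of $\mathcal P(\mathfrak k)$. This recovers the classical fact that a Euclidean Ricci-flat Berger algebra is a direct sum of Ricci-flat blocks. The indefinite version is the Ricci-flat part of Berger's list. We need it in algebraic form, so we include a proof.

**Lemma 4.** *A nonzero irreducible Ricci-flat Berger algebra $\mathfrak h\subset\mathfrak{so}(V)$ is one of*
$$\mathfrak{so}(V),\ \mathfrak{su}(r,s),\ \mathfrak{sp}(r,s),\ \mathfrak g_2,\ \mathfrak g_{2(2)},\ \mathfrak{spin}(7),\ \mathfrak{spin}(3,4),\ \mathfrak{so}(m,\mathbb C),\ \mathfrak g_2^{\mathbb C},\ \mathfrak{spin}(7,\mathbb C).$$

*Proof.* The algebra is reductive. By Schur's lemma, a nonzero central element is a multiple of a skew complex structure $J$. For $R\in\mathcal K_0(\mathfrak h)$ the Ricci form $\operatorname{tr}(JR(\cdot,\cdot))$ vanishes, so $J$ is not in the span of the values. Hence $\mathfrak h$ is semisimple.

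Conjugate a compact real form $\mathfrak u$ of $\mathfrak h_{\mathbb C}$ into $\mathfrak{so}(N)$, where $N=\dim V$. Since $\mathcal K_0$ commutes with complexification, $\mathfrak u$ is a sum of Euclidean Ricci-flat blocks. The module $V_{\mathbb C}$ has no fixed vector and at most two irreducible summands.

If there are two blocks, both are absolutely irreducible and complex conjugation exchanges them. This gives the three complex algebras.

If there is one block, $\mathfrak h$ is a real form of its complexification. For $\mathfrak u=\mathfrak{su}(m)$ with $m\ge3$, or $\mathfrak u=\mathfrak{sp}(m)$ with $m\geq1$, the commutant of $\mathfrak h$ is a division algebra of dimension two or four whose imaginary part is skew. This gives $\mathfrak{su}(r,s)$ and $\mathfrak{sp}(r,s)$. In the remaining cases, the real forms for which the representation is real are those listed. ∎

## 3. Proof of Theorem A

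Regard $\mathfrak h$ as a parallel subbundle of $\mathfrak{so}(\mathcal T)$. Since $\kappa$ takes values in $\mathfrak h$, so does
$$\delta\kappa(\eta)=-\textstyle\sum_a\varepsilon_a(\nabla_{e_a}\kappa)(e_a,\eta),$$
where $(e_a)$ is an orthonormal frame with signs $\varepsilon_a$. Define $\hat{\mathsf C}(\eta)\in\mathfrak{so}(TM)$ by $\langle\hat{\mathsf C}(\eta)\zeta,\zeta'\rangle=\langle\mathsf C(\zeta,\zeta'),\eta\rangle$. Equations (1), (2) and the contracted Bianchi identity give the standard formula
$$\delta\kappa(\eta)=(n-4)\hat{\mathsf C}(\eta)-X\wedge\mathsf B\eta ,$$
where the Bach tensor $\mathsf B$ is symmetric and trace-free. For $n\ne4$, define $\mathbf R\in\Lambda^2\mathcal T^*\otimes\mathfrak h$ by
$$\mathbf R(X,\cdot)=0,\qquad\mathbf R(\xi,\eta)=\kappa(\xi,\eta),\qquad\mathbf R(Y,\eta)=\tfrac1{n-4}\,\delta\kappa(\eta).$$

All values of $\mathbf R$ annihilate $X$, so the Bianchi identity holds on triples containing $X$. On the other triples it follows from the cyclic identities for $\mathsf W$ and $\mathsf C$ and the symmetry of $\mathsf B$. The components of the Ricci contraction are traces of $\mathsf W$, $\mathsf C$ and $\mathsf B$, so they vanish.

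Thus $\mathbf R\in\mathcal K_0(\mathfrak h)$ at every point. Its values include those of $\kappa$, which span $\mathfrak h$. ∎

**Remark 5.** Up to a constant, $\mathbf R$ is Gover's $W$-tractor [Go]. When $M$ lies in a Ricci-flat cone as in §2.2, it equals $\hat R|_M$ [ČG1, GP]. That its values lie in the infinitesimal holonomy was used in [ČGGH].

## 4. Proof of Theorem B

### 4.1 The complex cases

**Proposition 6.** *Let $n=2m-2$.*

*(a) If $\mathfrak h\subset\mathfrak{so}(m,\mathbb C)$, then near each point of a dense open set the conformal class contains $\operatorname{Im}g_N$. Here $g_N$ is a holomorphic metric in complex dimension $m-1$ with $\operatorname{Ric}=(m-2)g_N$.*

*(b) For any such $g_N$, the conformal holonomy algebra of $\operatorname{Im}g_N$ is the holonomy algebra of the holomorphic cone $dw^2+w^2g_N$.*

*Proof.* (a) There is a parallel symmetric endomorphism $J$ of $\mathcal T$ with $J^2=-1$. If $\langle JX,X\rangle$ vanished on an open set, differentiation would give $JX\in\mathbb RX$, which is impossible.

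Off the zero set, choose the metric and the sign of $J$ so that $\langle JX,X\rangle=1$. Differentiation gives $JX\perp TM$. As $JX$ is null, $JX=Y$. By (1), $J|_{TM}=\mathsf P$, and this is a $\nabla^g$-parallel symmetric complex structure.

Hence $g=\operatorname{Re}G$ for a holomorphic metric $G$, and $\operatorname{Ric}_g=2\operatorname{Re}\operatorname{Ric}_G$ [BFV]. Since $\operatorname{tr}\mathsf P=0$, we also have $\operatorname{Ric}_g=(n-2)\operatorname{Re}(iG)$. So $g_N=iG$ has the required properties.

(b) The real part of the holomorphic cone is a Ricci-flat cone with the same connection. Along $w=e^{-i\pi/4}$ its Euler field is null, and the induced metric is $\operatorname{Im}g_N$. Apply (3). ∎

For $m\le4$, the metric $g_N$ has constant curvature and its cone is flat. Thus $\mathfrak h\subset\mathfrak{so}(m,\mathbb C)$ forces $\mathfrak h=0$ when $m\le4$.

### 4.2 Necessity

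For $n\ne4$, combine Theorem A, Lemma 4 and the last observation. Since $V$ is indefinite of dimension at least five, only rows 1–8 remain.

Let $n=4$. If $V_{\mathbb C}$ is irreducible, then $\mathfrak h_{\mathbb C}$ is semisimple. The only orthogonal six-dimensional irreducible representation of a semisimple algebra has image $\mathfrak{so}(6,\mathbb C)$. Indeed, the others are symplectic (for $\mathfrak{sl}_2$, $\mathfrak{sp}_6$, $\mathfrak{sl}_2\oplus\mathfrak{sl}_2$) or not self-dual (for $\mathfrak{sl}_3$, $\mathfrak{sl}_6$, $\mathfrak{sl}_2\oplus\mathfrak{sl}_3$).

If $V_{\mathbb C}$ is reducible, the commutant of $\mathfrak h$ is $\mathbb C$, because $4\nmid6$. Its generator $J$ is symmetric or skew. The symmetric case was just excluded.

In the skew case $\mathfrak h\subset\mathfrak{su}(1,2)$, up to the sign of the metric, because unitary conformal holonomy algebras are special unitary [L2, ČG2]. Irreducibility on $\mathbb C^3$ leaves $\mathfrak{su}(1,2)$ and the real forms of $\mathfrak{so}(3,\mathbb C)$. The latter preserve a real three-dimensional subspace, so $\mathfrak h=\mathfrak{su}(1,2)$.

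### 4.3 Cones with prescribed holonomy

**Lemma 7.** *Every Ricci-flat block $\mathfrak k\subset\mathfrak{so}(V')$ with $\dim V'\ge5$ is the holonomy algebra of an analytic Ricci-flat cone. For $\mathfrak{so}(V')$, the nonzero number $\langle T,T\rangle$ may have any sign available in $V'$. For $\mathfrak{su}(1,m)$, the field $T$ may be taken timelike.*

*Proof.* The special algebras are realised by Riemannian cones [Bä, Ar].

For $\mathfrak{so}(V')$, take the Ricci-flat cone over an Einstein product of two space forms, each of dimension at least two. Its curvature operator is invertible on $\Lambda^2T^\perp$, so the holonomy contains $\mathfrak{so}(T^\perp)$. Since $(\nabla_\xi\hat R)T=-\hat R\xi$, the holonomy does not annihilate $T$. Hence it is $\mathfrak{so}(V')$.

For $\mathfrak{su}(1,m)$, take the Ricci-flat Kähler cone over the Lorentzian Sasaki–Einstein bundle over the Kähler–Einstein product $\mathbb CH^1\times\mathbb CH^{m-1}$. For $u,v$ tangent to different factors, $\hat R(u,v)$ is a nonzero multiple of $u\wedge v+Ju\wedge Jv$. These elements generate $\mathfrak{su}(m)$. The same derivative formula shows that the holonomy contains the summand $\mathbb C^m$ of $\mathfrak{su}(1,m)$, and this summand generates the algebra. ∎

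### 4.4 Existence

**Rows 6–8.** Complexify a Riemannian cone from Lemma 7 with holonomy $\mathfrak{so}(m)$, $\mathfrak g_2$ or $\mathfrak{spin}(7)$, as in [ACL]. An analytic holonomy algebra is spanned by the derivatives of the curvature at one point, so the holonomy is complexified too. Now apply Proposition 6(b).

**Rows 1, 2, 4, 5.** Let $\mathfrak s$ be the simple algebra in question. Consider, respectively, conformal structures, Levi-nondegenerate real hypersurfaces, generic 2-plane fields in dimension five, and generic 3-plane fields in dimension six. Each has a canonical $\mathfrak s$-valued Cartan connection, and this induces the normal conformal connection of the associated conformal structure [ČG2, N, Br, HS]. It therefore suffices to find such a structure whose Cartan connection has holonomy $\mathfrak s$.

These structures are given by free data subject to open conditions, and a generic one is not flat. So we can deform the flat model $\Gamma/P$, where $\Gamma$ is connected with Lie algebra $\mathfrak s$, inside a small closed ball $D$ so that it is not flat. Outside $D$ the adjoint tractor bundle remains canonically trivial. In this trivialisation the holonomy algebra contains some $A\ne0$.

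If the translates $\gamma_1D,\dots,\gamma_kD$ are disjoint, we can insert the translated deformation in each. The holonomy then contains every $\operatorname{Ad}(\gamma_j)A$.

We choose the $\gamma_j$ inductively. The ball $D$ can be contracted to a point by elements of $P$, and $\Gamma$ is transitive. So the $\gamma$ for which $\gamma D$ misses the earlier balls form a nonempty open set. By analyticity, the corresponding elements $\operatorname{Ad}(\gamma)A$ span a nonzero ideal, which is $\mathfrak s$. Hence we can increase the span at each step until it equals $\mathfrak s$.

**Row 3.** Let $V=\mathbb H^{r,s}$ with Hermitian form $(\cdot,\cdot)$, and put $m=r+s$. Write $V=X\mathbb H\oplus V'\oplus X'\mathbb H$, where $X,X'$ are null, orthogonal to $V'$, and $(X,X')=1$. Choose $a\in\mathfrak{sp}(V)$ with $aX=0$ and $aX'=Xi$ that restricts to an automorphism of $V'$.

Add an orthogonal unit vector $e_0$. Define $A\in\mathfrak{sp}(V\oplus e_0\mathbb H)$ by
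$$Av=av+e_0(X',v)\quad(v\in V),\qquad Ae_0=-X'.$$
The moment map $z\mapsto(z,Az)$ vanishes at $X$, and $AX=e_0$ is a unit vector. So the local hyperkähler quotient by $\exp(\mathbb RA)$ exists near $X$. It is a Ricci-flat cone with holonomy in $\mathfrak{sp}(V)$. At the base point its tangent space is $V$ and its Euler vector is $X$.

Let $I_0=1$, and let $I_1,I_2,I_3$ be the complex structures. On $V$, the shape operators of the level set are $\pm I_\nu a$ for $\nu=1,2,3$, and the O'Neill tensor is $-\langle a\,\cdot,\cdot\rangle e_0$. The Gauss and O'Neill equations give
$$\hat R(u,v)=-\sum_{\nu=0}^3I_\nu au\wedge I_\nu av-2\langle au,v\rangle a=a\xi a+\tfrac14\operatorname{tr}_{\mathbb R}(a\xi)\,a,$$
where $\xi=\sum_\nu I_\nu u\wedge I_\nu v$.

These $\xi$ span $\mathfrak{sp}(V)$. Since $\ker a=X\mathbb H$, the elements $a\xi a$ span $\mathfrak s_X=\{B\in\mathfrak{sp}(V):BX=0\}$. Choose $a'$ with $aa'a=a$. Then $\hat R(u,v)$ is the image of $a\xi a$ under the map
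$$B\mapsto B+\tfrac14\operatorname{tr}(a'B)\,a .$$
This map is invertible on $\mathfrak s_X$, because $1+\frac14\operatorname{tr}(a'a)=m$. So the values of $\hat R$ span $\mathfrak s_X$ at the base point. By semicontinuity of rank, the same holds nearby.

Take a small $M$ through the base point as in §2.2. Here $n=4m-2\ne4$, so Remark 5 gives $\mathfrak s_X\subset\mathfrak h$ at every point. Differentiating $BX=0$ for sections $B$ of $\mathfrak s_X$ gives $\mathfrak hX\supset\mathfrak s_X(X^\perp)$. The latter space contains $Xcc'$ for all $c,c'\in\operatorname{Im}\mathbb H$, so it contains $X\mathbb H$.

Therefore $\mathfrak h$ contains the stabiliser of $X\mathbb H$, which is a maximal subalgebra of $\mathfrak{sp}(V)$. If $\mathfrak h$ were equal to it, $X\mathbb H$ would be parallel, contrary to Lemma 1. Thus $\mathfrak h=\mathfrak{sp}(r,s)$. This proves Theorem B. ∎

## 5. Proof of Theorem C: necessity

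### 5.1 No invariant null plane

Suppose first that there is no invariant null line either. Then $V$ is an orthogonal sum of irreducible subspaces. Theorem B, or Lemmas 3 and 4, give (I).

Suppose next that $\mathbb RI$ is an invariant null line. Then $\mathfrak hI=0$ by Lemma 2. At generic points we may take $Y\in\mathbb RI$, so that $\kappa=\mathsf W$. Hence the image $\mathfrak k$ of $\mathfrak h$ in $\mathfrak{so}(I^\perp/\mathbb RI)$ is a Ricci-flat Berger algebra.

This image preserves no null line. By the Bianchi identity and Lemma 4, $I^\perp/\mathbb RI=V_0\oplus\dots\oplus V_r$ and $\mathfrak k=\bigoplus_{i\ge1}\mathfrak k_i$ is a sum of Ricci-flat blocks.

Since $\mathfrak k$ is semisimple, the Levi–Malcev theorem gives $\mathfrak h=\mathfrak k\ltimes(I\wedge V')$ after conjugation, for some submodule $V'$. Lemma 2 gives $\mathfrak hV_0=0$, so $V'$ is a sum of some of the $V_i$ with $i\geq1$. Each omitted $V_i$, $i\geq1$, is invariant, so it has dimension at least five by Lemma 3. This is (II).

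### 5.2 An invariant null plane $L$

Put $E=L^\perp/L$. Let $\mathfrak g$ be the image of $\mathfrak h$ in $\mathfrak{gl}(L)\oplus\mathfrak{so}(E)$, and let $\mathfrak a$ and $\mathfrak k$ be its two projections. Let $U\subset L\otimes E$ be the image of $\mathfrak h\cap\mathfrak n$.

**Step 1: the curvature.** At a generic point choose $Y\in L$. Let $\ell$ span $L\cap X^\perp$. Write $TM=\mathbb R\ell\oplus E\oplus\mathbb R\ell^*$, with $\ell^*$ null, orthogonal to $E$, and $\langle\ell,\ell^*\rangle=1$. By Lemma 1, we may assume that $\ell$ avoids any given finite set of invariant lines in $L$.

The elements that preserve $L$ and annihilate $X$ are the triples
$$(\alpha,B,t)=\alpha+B+\ell\wedge t,\qquad\alpha\in\operatorname{Hom}(L,\mathbb R\ell),\quad B\in\mathfrak{so}(E),\quad t\in E.$$

As $\kappa$ preserves $L$, equation (2) shows that $\mathsf W$ preserves $\mathbb R\ell$ and that $\mathsf C=c\otimes\ell$ for a 2-form $c$. The trace and cyclic identities for $\mathsf C$ give $c(\ell,\cdot)=0$ and $c|_{\Lambda^2E}=0$. The symmetries of $\mathsf W$ give $\mathsf W(\ell,e)=0$ and $\mathsf W(e,e')\ell=0$ for $e,e'\in E$.

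Now take the Ricci contraction of $\mathsf W$ on the pairs $(\ell,\ell^*)$, $(e,e')$, $(\ell^*,e)$ and $(\ell^*,\ell^*)$. Its vanishing gives (compare [GL])
$$\begin{aligned}\kappa(\ell,e)&=0,&\qquad\kappa(e,e')&=(0,\,R(e,e'),\,Q^*(e,e')),\\ \kappa(\ell,\ell^*)&=(0,0,\lambda),&\kappa(\ell^*,e)&=(\alpha_e,\,Q(e),\,Se).\end{aligned}\tag{5}$$
Here $R\in\mathcal K_0(\mathfrak k)$, $Q\in\mathcal P(\mathfrak k)$, $S$ is symmetric and trace-free, and
$$\langle Q^*(e,e'),e''\rangle=\langle Q(e'')e,e'\rangle,\qquad\lambda=\operatorname{tr}Q,\qquad\operatorname{tr}\alpha_e=\langle\lambda,e\rangle. \tag{6}$$

By (F1), $E$ and $\mathfrak k$ decompose as in (III). Correspondingly $Q=\sum_{i\ge1}Q_i$ and $R=\sum_{i\ge1}R_i$. If $\mathfrak a\subset\mathfrak{sl}(L)$, then $\lambda=0$ at all generic points. In that case (F2) shows that each $\mathfrak k_i$ is special or is $\mathfrak{so}(m)$ with $m\ge3$.

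**Step 2: $\mathfrak a$ is $0$, $\mathfrak a_I$, $\mathfrak{sl}(L)$ or $\mathfrak{gl}(L)$.** By (5), $\mathfrak a$ is spanned by maps of rank at most one. If it is irreducible, it cannot lie in a copy of $\mathbb C$, so it contains $\mathfrak{sl}(L)$.

Otherwise Lemma 2 gives $\mathfrak a\subset\mathfrak a_I$ for some $I$. If $\dim\mathfrak a=1$, then $\mathfrak hL$ is an invariant line, and Lemma 2 gives the contradiction $\mathfrak hL=0$.

**Step 3: $\mathfrak g=\mathfrak a\oplus\mathfrak k$.** If not, $\mathfrak g$ is a fibre product over a nonzero common quotient of $\mathfrak a$ and $\mathfrak k$. The only nonzero quotient of $\mathfrak a$ of compact type is given by the trace. So the trace is nonzero on $\mathfrak a$, and there is a central $Z\in\mathfrak k$ with $\operatorname{tr}\alpha=\operatorname{tr}(ZB)$ for all $(\alpha,B)\in\mathfrak g$.

Sum the cyclic identity for $Q$ over the triples $(e,e_j,Ze_j)$. This gives $\operatorname{tr}(ZQ(e))=2\langle Z\lambda,e\rangle$. By (6), $\lambda=2Z\lambda$. Since $Z$ is skew, $\lambda=0$. Then $\mathfrak a$ is trace-free, a contradiction.

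The $E_i$ have no $\mathfrak k$-submodules in common. Hence $U=\bigoplus U_i$, with $\mathfrak g$-submodules $U_i\subset L\otimes E_i$.

**Step 4: splitting modulo $\Lambda^2L$.** We use cocycles, as in [ACL]. Fix a complement $L^*$. Then $\mathfrak h+\Lambda^2L$ is determined by $U$ and by cocycles
$$c_i:\mathfrak g\to N_i=(L\otimes E_i)/U_i .$$
Conjugation by $\exp(L\otimes E)$ changes these by arbitrary coboundaries.

By Hochschild–Serre, $H^1(\mathfrak g,N_i)=0$ if a reductive ideal of $\mathfrak g$ acts semisimply on $N_i$ without nonzero invariants. For $i\ge1$ use $\mathfrak k_i$. For $i=0$ and $\mathfrak a\supset\mathfrak{sl}(L)$ use $\mathfrak{sl}(L)$; in this case $U_0=L\otimes E_0'$ automatically. For $\mathfrak a=0$, the algebra $\mathfrak g=\mathfrak k$ is semisimple, and Whitehead's lemma applies.

There remains the case $i=0$, $\mathfrak a=\mathfrak a_I$. Here $U_0=L\otimes E_0'+I\otimes E_0''$ with $E_0'\subset E_0''$. A nonzero idempotent $D\in\mathfrak a_I$ acts as the identity on the quotient $(L/\mathbb RI)\otimes(E_0/E_0')$ of $N_0$. The eigenvalues of $\operatorname{ad}D$ on $\mathfrak g$ are $0$ and $-1$. So $D$ acts invertibly on 1-cochains with values in this quotient. It also acts trivially on cohomology, so that cohomology vanishes.

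After conjugation, therefore, $\mathfrak he\subset\mathbb RI$ for every $e\in E_0$ orthogonal to $E_0'$. Lemma 2 gives $\mathfrak he=0$. Thus $E_0''=E_0'$ and $c_0=0$.

In every case we may now assume
$$\mathfrak h+\Lambda^2L=(\mathfrak a\oplus\mathfrak k)\ltimes(U\oplus\Lambda^2L). \tag{7}$$
If $U_i=0$ with $i\ge1$, then $E_i$ is invariant, so $\dim E_i\ge5$ by Lemma 3. If $U=0$, the four-dimensional space $L\oplus L^*$ is invariant, so $\mathfrak a=0$ by Lemma 3.

**Step 5: indices that are not full.** Let $i\ge1$ be such an index. If $U_i$ meets $\ell\otimes E_i$ nontrivially, then $U_i=\ell\otimes E_i$ and $\mathbb R\ell$ is invariant. So at a generic point $\ell\otimes E_i$ embeds in $N_i$.

In the splitting of Step 1, the cocycle $c_i$ is the coboundary of some $w\in N_i$. Hence $\ell\otimes t_i=Bw$ in $N_i$ for every $(0,B,t)\in\mathfrak h$, where $t_i$ is the $E_i$-component of $t$. Projecting $\mathfrak k$-equivariantly onto $\ell\otimes E_i$ gives $t_i=Bw'$ for a fixed $w'\in E_i$.

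Move $\ell^*$ and $E$ by a suitable element of $\exp(\ell\wedge E_i)$. This fixes $X$, $Y$ and $\ell$, and it arranges that
$$t_i=0\quad\text{for all }(0,B,t)\in\mathfrak h. \tag{8}$$
We do this for all non-full indices at once.

Applied to $\kappa(e,e')$, equation (8) gives $Q_i=0$. So $\mathfrak k_i$ is spanned by the values of the tensors $R_i$, and it is a Ricci-flat block.

If $\mathfrak a\not\subset\mathfrak{sl}(L)$, then $\operatorname{tr}Q_j\ne0$ for some $j$ at some generic point. This $j$ is full, and $\mathfrak k_j$ is not special by (F2).

**Step 6: $U_0$ when $\mathfrak a=0$.** The projection $\mathfrak k\ltimes\mathfrak n\to L\otimes E_0$ does not depend on the splitting. By (7) it maps $\mathfrak h$ onto $U_0$. By (5), $U_0$ is spanned by the tensors $\ell\otimes(Se)_0$. Every line of $L$ is now invariant, so $\ell$ may be required to avoid any finite set of lines.

Apply Kronecker's normal form to the pencil of contractions $U_0\to E_0$ by elements of $L^*$. The blocks with nonzero generic kernel are $S^{d+1}L\subset L\otimes S^dL$, and their sum is a scroll. Apart from finitely many lines $\mathbb R\ell$, every tensor $\ell\otimes e\in U_0$ lies in this scroll. Hence $U_0$ is a scroll. Its rank $\rho$ equals $\dim\{e:\ell\otimes e\in U_0\}$ for every $\ell\ne0$.

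Suppose that no index is full. Then (8) shows that $S$ maps into $E_0$, so $\operatorname{rank}S\le\rho$. A trace-free symmetric map of a Euclidean space cannot have rank one. So $\rho=1$ would force $S=0$ at all generic points, and then $U_0=0$, a contradiction. Thus $\rho\ne1$.

**Step 7: the centre of $\mathfrak n$.** If $[U,U]\ne0$, then $\Lambda^2L\subset\mathfrak h$, and (7) finishes the proof.

Suppose that $[U,U]=0$. The bracket of $l\otimes e$ and $l'\otimes e'$ is $\pm\langle e,e'\rangle\,l\wedge l'$. So $U$ contains no subspace $L\otimes e$ with $e\neq0$. It also contains no nonzero scroll, as one sees by taking two nearby values of $\ell$. By Steps 4–6, $\mathfrak a=0$, $U_0=0$, and no index is full.

For a generic basis $I_1,I_2$ of $L$, each proper nonzero $U_i$ has the form
$$U_\tau=\{I_2\otimes e-I_1\otimes\tau e:\ e\in E_i\},\qquad\tau\in\operatorname{End}_{\mathfrak k_i}(E_i). \tag{9}$$
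This space is abelian only if $\tau$ is symmetric, hence a real scalar. So each nonzero $U_i$ equals $l_i\otimes E_i$ for some $l_i\in L$.

By (7), a curvature value is $\sum(B_i+l_i\wedge t_i)+\omega$ with $\omega\in\Lambda^2L$, where $t_i=0$ if $U_i=0$. It annihilates $X$. Writing $X_i$ for the $E_i$-component of $X$, we get
$$B_iX_i+\langle l_i,X\rangle t_i=0,\qquad\omega X=\textstyle\sum\langle t_i,X_i\rangle l_i .$$
At generic points the first equation gives $t_i\perp X_i$, and the second then gives $\omega=0$. Thus $\mathfrak h=\mathfrak k\ltimes U$. This completes the proof of necessity. ∎

## 6. Proof of Theorem C: existence

### 6.1 Families (I) and (II)

For (I), the case $V=V_1$ is covered by Theorem B. Otherwise split $V_0$ into lines, viewed as flat cones, and realise the blocks by Lemma 7. We can choose one cone with timelike Euler field and another with spacelike Euler field. The product of all cones but the first has points where $T$ is spacelike. Apply (4) near such a point. By analyticity, localising does not change the holonomy algebras.

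For (II), consider a simply connected Ricci-flat manifold whose holonomy is a block $\mathfrak k\subset\mathfrak{so}(V')$. Its affine holonomy is $\mathfrak k$ if it is a cone, and $\mathfrak k\ltimes V'$ otherwise. Cones are supplied by Lemma 7. Examples that are not cones exist for every Euclidean or Lorentzian block:

* For $\mathfrak{so}(V')$, take the Schwarzschild–Tangherlini metric. Its curvature operator is invertible.
* For the special algebras, take the complete metrics of Calabi and Bryant–Salamon [Ca, BS]. A complete Riemannian manifold with $\nabla T=\mathrm{Id}$ is flat.

These metrics are analytic, so we may restrict them to balls. Their products with each other, with cones and with flat space realise (II).

### 6.2 Walker metrics

For (III) we use metrics
$$g=2\,du\,dv+h(u)+2A(u)\,du+(vH_1+H_0)\,du^2 .$$
Here $h(u)$ is a Riemannian metric and $A(u)$ is a 1-form in the variables $x$, and $H_0,H_1$ are functions of $(u,x)$. Put $F=d_xA$, and write a dot for $\partial_u$. By [GiP] (see also [GL]), $g$ is Ricci-flat if and only if $\operatorname{Ric}(h)=0$, $\Delta H_1=0$, and
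$$\nabla^jF_{ij}+\partial_iH_1+\nabla^j\dot h_{ij}-\partial_i\operatorname{tr}\dot h=0, \tag{10}$$
$$\Delta H_0=\tfrac12F^{ij}F_{ij}+\tfrac12|\dot h|^2-\operatorname{tr}\ddot h+2\nabla^i\dot A_i+2A^i\partial_iH_1+H_1\big(\nabla^iA_i-\tfrac12\operatorname{tr}\dot h\big). \tag{11}$$

In that case (1) gives $\nabla Y=0$ and $\nabla\partial_v=du\otimes(\frac12H_1\partial_v-Y)$. So $L=\operatorname{span}(Y,\partial_v)$ is parallel. We identify $E=L^\perp/L$ with the span of the fields $\partial_i-A_i\partial_v$.

If $H_1=0$, then $I_1=Y$ and $I_2=\partial_v+uY$ are parallel, and $\ell(u)=\partial_v=I_2-uI_1$. By (1), the connection on $L^\perp$ consists of the induced connection $\nabla^E$ and the $(L\otimes E)$-valued form
$$\theta(\xi)=I_1\otimes\xi^E+\ell(u)\otimes(\nabla^g_\xi\partial_u)^E. \tag{12}$$

We use three building blocks.

**(a) Plane waves.** Let $h=dx^2$, $A=0$, $H_1=0$ and $H_0=\langle S(u)x,x\rangle$. Then $\nabla^E$ is trivial and $\theta=I_1\otimes dx-\ell(u)\otimes S(u)x\,du$. Computing $d\theta$ gives
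$$U=\operatorname{span}_u\ \ell(u)\otimes\operatorname{im}S(u).$$
This block contributes $2\operatorname{tr}S$ to the left side of (11).

**(b) Twisted products.** Let $(N,h_0)$ be a Ricci-flat ball from §6.1 with holonomy $\mathfrak k_i$. Let $\tau=a+bJ\in\operatorname{End}_{\mathfrak k_i}(E_i)$, where $a,b\in\mathbb R$, and $J$ is a parallel orthogonal complex structure if $b\ne0$. On an interval where $f=(u-a)^2+b^2>0$, put
$$h=fh_0,\qquad F=2b\,h_0(J\cdot,\cdot),\qquad\dot A=0,\qquad H_0=H_1=0 .$$
Equation (10) is clear. Equation (11) reduces to the identity $2b^2+\frac12\dot f^2-f\ddot f=0$.

For a vector field $e$ on $N$, the Christoffel symbols give
$$(\nabla^g_e\partial_u)^E=\nabla^E_{\partial_u}e=(u-\tau)^{-1}e,\qquad(\nabla^g_{\partial_u}\partial_u)^E=0.$$
So $e\mapsto(u-\tau)e$ is a parallel isometry from $E$ to the pullback of $TN$. Under this isometry, (12) becomes
$$\theta(e)=I_2\otimes e-I_1\otimes\tau e,\qquad\theta(\partial_u)=\theta(\partial_v)=0 .$$
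This is the affine connection of $N$, with the translations identified with the space $U_\tau$ of (9). We obtain $U_i=U_\tau$ if $N$ is not a cone, and $U_i=0$ if it is.

**(c) Flat screens.** This block adapts Galaev's construction [G2]. Let $\mathfrak k'\subset\mathfrak{so}(E')$ be a Riemannian holonomy algebra, with $d=\dim E'\ge2$. Choose $Q_1,\dots,Q_k\in\mathcal P(\mathfrak k')$ whose values span $\mathfrak k'$. Put $Q(u)=\sum\varphi_\nu(u)Q_\nu$, where the $\varphi_\nu$ are bump functions with disjoint supports. Take
$$h=dx^2,\qquad F_{ij}=\langle Q(u)(x)e_i,e_j\rangle,\qquad H_1=\langle\operatorname{tr}Q(u),x\rangle .$$

The form $F$ is closed by the cyclic identity, and (10) holds. Choose $A$, and a solution $H_0$ of (11), polynomial in $x$ and zero for $u$ outside the supports. On a further $u$-interval, insert a plane wave with $S$ trace-free and somewhere invertible. Call the resulting Ricci-flat metric $g'$.

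The plane wave puts all of $\mathfrak n'=(L\otimes E')\oplus\Lambda^2L$ in the holonomy. The connection $\nabla^E=d+\frac12Q(u)(x)\,du$ has holonomy $\mathfrak k'$. The curvature on $L$ has trace $\frac12dH_1\wedge du$. By Steps 2 and 3, the conformal holonomy of $g'$ is
$$(\mathfrak a\oplus\mathfrak k')\ltimes\mathfrak n'.$$
Here $\mathfrak a=0$ if all $Q_\nu$ are trace-free, and $\mathfrak a=\mathfrak a_I$ otherwise. By (F2), the first choice is available in the first two rows of the table in (III), and the second is available in the last row.

### 6.3 Family (III)

**The case $\mathfrak a=0$.** Take the sum of the following blocks, with common coordinates $u,v$ and separate $x$-variables:

* block (c), with trace-free $Q_\nu$, on the sum of the full $E_i$, if there are any;
* block (b) for each non-full $i\ge1$;
* block (a) on $E_0$, with $\operatorname{im}S(u)=\operatorname{span}_\nu\,j_\nu(\ell(u)^{d_\nu})$.

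Equations (10) and (11) are additive. If $\rho\ne1$, choose $S(u)$ trace-free. If $\rho=1$, there is a full index. In that case subtract $\operatorname{tr}S(u)\,y^2$ from $H_0$, where $y$ is a coordinate of block (c), and take the plane wave in that block large enough to remain somewhere invertible. The sum is then Ricci-flat.

By (12), the connection on each subbundle $L\oplus E_i$ is that of its own block. By §5.2, the holonomy is determined by the pairs $(\mathfrak k_i,U_i)$. These are the prescribed ones.

In the remaining cases, let $E'$ be the sum of $E_0'$ and the full $E_i$, and let $\mathfrak k'$ be the sum of the full $\mathfrak k_i$.

**The case $\mathfrak a=\mathfrak a_I$.** For a non-full index, $U_i$ is $I\otimes E_i$ or $0$. Take block (c) with some $\operatorname{tr}Q_\nu\ne0$. Multiply it by flat space and by the appropriate Riemannian factors from §6.1. The affine holonomy of a product is the direct sum of the affine holonomies, so we obtain the prescribed algebra.

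**The cases $\mathfrak a=\mathfrak{sl}(L)$ and $\mathfrak a=\mathfrak{gl}(L)$.** Here $U=L\otimes E'$, and $d=\dim E'\ge1$. Take $g'$ from block (c), with all $Q_\nu$ trace-free exactly when $\mathfrak a=\mathfrak{sl}(L)$. If $d=1$, let $g'$ be flat.

Choose a bump function $\varphi(u)$ supported in an interval where $g'=2\,du\,dv+dx^2$. For $t>0$ put
$$\hat g=2\,dt\,ds+t^2\big(g'+f\,du^2\big),\qquad f=\varphi(u)\Big(x_1^3-\frac6d\,\sigma x_1\Big),\qquad\sigma=\frac st .$$
This is a cone, with $T=t\partial_t+s\partial_s$.

Off the support of $\varphi$, it is Ricci-flat because $g'$ is. On the chosen interval it is the ambient ansatz for a pp-wave [LN]. There the Ricci equation is $2\sigma f_{\sigma\sigma}-d\cdot f_\sigma-\Delta f=0$, which $f$ satisfies.

With $\beta=t\,du$, one computes
$$\hat\nabla dt=-\tfrac3d\,\varphi x_1\,du\otimes\beta,\qquad\hat\nabla\beta=du\otimes\big(\tfrac12H_1\beta-dt\big).$$
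So $L=\operatorname{span}(\partial_s,\partial_v)$ is parallel. In the frame $t^{-1}\partial_i$, the connection form of $L^\perp/L$ is still $\frac12Q(u)(x)\,du$. Both induced connections are pulled back from $M=\{t=1,\ s=0\}$.

Where $\varphi\ne0$, the local holonomy on $L$ is nonzero and trace-free, so it is $\mathfrak{sl}(L)$ by Step 2. Globally it is $\mathfrak{gl}(L)$ exactly when $H_1\not\equiv0$.

The holonomy of $M$ contains $\mathfrak n'$. For $d\ge2$ this comes from the plane wave. For $d=1$ it follows from $U\ne0$, proved in Step 4. By Step 3, $M$ has conformal holonomy $(\mathfrak a\oplus\mathfrak k')\ltimes\mathfrak n'$. This settles the case $E'=E$.

The region $\mathcal C_-=\{s<0\}$ is a timelike cone, and it has the same holonomy algebra. Indeed, its connections on $L$ and $L^\perp/L$ are pulled back from $M$. For $d\ge2$, its holonomy contains $\mathfrak n'$ because over the plane-wave interval the whole connection is pulled back from $M$. For $d=1$, apply Step 4 to the link of $\mathcal C_-$, using (4) with $N_+$ a point.

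Finally, suppose that $E'\ne E$. The complement of $E'$ is a sum of trivial lines and Ricci-flat blocks of dimension at least five. Let $\mathcal C_+$ be the corresponding product of Riemannian cones from Lemma 7. Then (4) gives the prescribed algebra. This proves Theorem C. ∎
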